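\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb R}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Ein{\operatorname{Ein}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ug{\underline g}
\newcommand\bg{\bar g}
\newcommand\cL{\mathcal L}
\newcommand\cU{\mathcal U}
\newcommand\cP{\mathcal P}
\newcommand\cC{\mathcal C}
\newcommand\cN{\mathcal N}
\newcommand\sr{\mathsf r}
\newcommand\sh{\mathrm{sh}}
\newcommand\les{\lesssim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Newtonian motion of black holes]{Newtonian motion of black holes in vacuum spacetimes, a low energy approach}
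\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every collision-free solution of the Newtonian $N$-body problem, on any compact time interval, is a limit of exact asymptotically flat solutions of the Einstein vacuum equation in which the bodies are black holes. The proof combines the low energy theory of linearized gravity on Schwarzschild space with a Gevrey algebra adapted to the slow time.
\end{abstract}
\maketitle

\section{Introduction and outline}
In this paper we derive Newton's law of gravitation for black holes from the Einstein vacuum equation $\Ric(g)=0$. Given masses $m_1,\dots,m_N>0$ and a collision-free solution of
\begin{equation}\label{eq:Newton}
q_a''=\sum_{b\neq a}m_b\frac{q_b-q_a}{|q_b-q_a|^3},\qquad 0\leq\tau\leq\tau_*,
\end{equation}
we construct vacuum spacetimes with $N$ black holes of these masses which follow $q$. We keep the masses fixed and let the speeds be of size $\ep\to0$. The separation and the orbital time are then of size
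$$
d=\ep^{-2},\qquad T=\ep^{-3},
$$
and $\tau=t/T$ is the slow time.

The problem goes back to Einstein, Infeld and Hoffmann \cite{EIH}, who found that the vacuum equation around a body determines its motion through surface integrals. Formal derivations for black holes were given by D'Eath \cite{DE} and by Thorne and Hartle \cite{TH}; see also \cite{Da,IFA,RF}. These arguments presuppose a family of solutions with suitable asymptotics. Such families have been constructed for weakly self-gravitating matter by Rendall \cite{Re} and Oliynyk \cite{Ol}. For several black holes there are constructions of initial data, with partial information on their evolution \cite{CM,CCI,SW}, and of spacetimes near the conformal boundary of de Sitter space \cite{H1}.

The closest earlier result is that of Hintz \cite{H2}, who glues a small Kerr black hole along a geodesic of a given spacetime. There the time interval is comparable to the length scale of the ambient geometry. In our scaling this corresponds to times $O(d)$, during which the velocities change by a relative amount $O(\ep)$. To see the orbits one has to go $\ep^{-1}$ times further, with no given background. We know of no earlier existence theorem in this regime.

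Let $\ug$ be the Minkowski metric. Let $\bg_a(x)$ be the Schwarzschild metric of mass $m_a$ in horizon penetrating harmonic coordinates, see Section~\ref{sec:equation}; its horizon is $|x|=m_a$. Our result is:

\begin{thm}\label{thm:main}
There is $c>0$ with the following property. Let $q$ be a collision-free solution of \eqref{eq:Newton}, and let $l\geq2$, $R_*>0$. For all sufficiently small $\ep$ there are smooth curves $z_a(t)$ and a smooth Lorentzian metric $g$ with $\Ric(g)=0$ on
$$
\mathcal M=\{0\leq t\leq\tau_*T,\ |x|\leq R_*T,\ |x-z_a(t)|\geq m_a/2\ \text{for all}\ a\}
$$
such that:
\begin{enumerate}
\item $|d^{-1}z_a(t)-q_a(t/T)|+|\ep^{-1}\dot z_a(t)-q_a'(t/T)|\leq\ep^c$.
\item With $r_0=\min(d,|x-z_1(t)|,\dots,|x-z_N(t)|)$ and $|\beta|\leq l$,
$$
\Big|\pa_{t,x}^\beta\Big(g-\ug-\sum_a\big(\bg_a(x-z_a(t))-\ug\big)\Big)\Big|\leq\ep^cr_0^{-1-|\beta|}.
$$
\item $(\mathcal M,g)$ lies in the Cauchy development of smooth vacuum data on the complement of $N$ balls in $\RR^3$. Outside a compact set these are Schwarzschild data whose mass is within $\ep^c$ of $\sum m_a$.
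\end{enumerate}
\end{thm}

By (ii), each body stays close to a Schwarzschild black hole, across its horizon, for the whole time. In particular the inner boundaries of $\mathcal M$ are spacelike and are foliated by trapped surfaces. No symmetry is assumed, and the mass ratios and $\tau_*$ are arbitrary. For instance, there are vacuum binaries of any eccentricity less than $1$ which complete any prescribed number of revolutions.

\begin{rem}
This is an existence theorem: our solutions are specially prepared, and we do not describe the evolution of all nearby data. The black holes have no spin in the limit. The exponent $c$ is small, and we do not obtain post-Newtonian corrections.
\end{rem}

The black holes drive each other at frequencies $\sigma\sim T^{-1}$, so this is a low energy problem. Vasy \cite{V2} proved resolvent estimates on asymptotically conic spaces which are uniform as $\sigma\to0$, by separating the region $r\ll|\sigma|^{-1}$, governed by the zero energy operator, from the region $r\gtrsim|\sigma|^{-1}$, governed by the model at infinity. H\"afner, Hintz and Vasy \cite{HHV} used these estimates to show that the resolvent of linearized gravity has a second order pole at $\sigma=0$. For us this pole, of size $T^2$, exactly balances the tidal field $d^{-3}$ of the other black holes. Thus the interaction is not a small perturbation, and this balance is Newton's law.

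We measure regularity in the slow time with Gevrey norms whose radius decreases, in the tradition of the Cauchy--Kovalevskaya theorem and of adiabatic theory \cite{Ne}. The $k$th derivative then behaves like a wave of frequency $k^{1+\delta}/T$ which is damped at a rate proportional to $k/T$, and we use the separation into regions of \cite{V2} for each $k$. For $k>T$ the damping is so strong that energy estimates suffice. Consequently the estimates for smaller $k$ may lose derivatives, and we never need to analyze the trapping of the $N$-body metric. The components in the zero energy nullspace are controlled by surface integrals.

In Section~\ref{sec:equation} we recall the linear theory and set up an equation which switches the interaction on slowly. Section~\ref{sec:algebra} introduces the norms and the bootstrap assumptions. Section~\ref{sec:regularity} reduces their improvement to pointwise estimates. We prove those in Section~\ref{sec:normal}, using the two normal operators, in Section~\ref{sec:zero}, which treats the nullspace and derives Newton's law, and in Section~\ref{sec:high}, which treats the remaining frequencies and finishes the proof.

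\section{The equation}\label{sec:equation}
The signature is $(-,+,+,+)$. We regard metrics as matrices of components in coordinates $(x^\lambda)=(t,x)$, and $I$ is the identity matrix. Put $\Gamma_\beta(g)=-g_{\beta\lambda}\Box_gx^\lambda$. The reduced Einstein operator is
\begin{equation}\label{eq:E}
E(g)_{\alpha\beta}=\Ric(g)_{\alpha\beta}-\pa_{(\alpha}\Gamma_{\beta)}(g)
=-\tfrac12g^{\mu\nu}\pa_\mu\pa_\nu g_{\alpha\beta}+F_{\alpha\beta}(g)(\pa g,\pa g),
\end{equation}
with $F$ analytic in $g$. For any four functions $\Upsilon_\beta$, the tensor $\pa_{(\alpha}\Upsilon_{\beta)}$ is the symmetric product $\sum_\lambda d\Upsilon_\lambda\,dx^\lambda$. The divergence of its trace reversal is therefore
\begin{equation}\label{eq:Bianchi}
\tfrac12\big(\Box_g\Upsilon_\beta+(\Box_gx^\lambda)\pa_\beta\Upsilon_\lambda\big),
\end{equation}
where $\Box_g$ is the scalar wave operator.

\subsection*{One black hole}
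Let $(\mathsf v,\sr,\theta,\phi)$ be ingoing coordinates for the Kerr metric with parameters $\mathfrak m$, $\mathfrak a$, and let $\sr_-$ be the radius of the inner horizon. The functions
$$
t=\mathsf v-\sr-2\mathfrak m\log(\sr-\sr_-),\quad
x^1+ix^2=(\sr-\mathfrak m+i|\mathfrak a|)e^{i\phi}\sin\theta,\quad x^3=(\sr-\mathfrak m)\cos\theta
$$
solve the wave equation \cite{CS}. The Kerr--Schild form shows that the metric components in these coordinates depend analytically on $\mathfrak m$ and on small $\mathfrak a\in\RR^3$. For the Schwarzschild metric $\bg$ of mass $m$, with $\varrho=|x|$ and $\sr=\varrho+m$, we have $\bg=\ug+2m\varrho^{-1}I+O(\varrho^{-2})$ and
\begin{equation}\label{eq:box}
\sr^2\Box_{\bg}=\pa_\varrho(\varrho^2-m^2)\pa_\varrho+\Delta_{\mathbb S^2}+8m^2\pa_t\pa_\varrho-(1+2m/\sr)(\sr^2+4m^2)\pa_t^2.
\end{equation}
We work in $\varrho\geq m/2$. There $dt$ is timelike, and the boundary is a spacelike future boundary. The smooth stationary separated solutions of the wave equation are Legendre polynomials in $\varrho/m$ times spherical harmonics. Hence \emph{smooth stationary solutions which are $o(\varrho)$ are constant}.

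Let $v\in\RR^3$ be small and let $G$ be a constant metric near $\ug$. Orthonormalizing $\pa_t+v\cdot\pa_x,\pa_1,\pa_2,\pa_3$ with respect to $G$ gives a linear change of coordinates. Applying it to Kerr and translating by $\mathfrak c\in\RR^3$ we obtain vacuum metrics in harmonic coordinates
$$
g_{v,\vartheta}(x-vt),\qquad\vartheta=(G,\mathfrak m,\mathfrak a,\mathfrak c)\in\RR^{17}.
$$
Here $g_{v,\vartheta}-G$ is a symbol of order $-1$ which depends analytically on $(v,\vartheta)$, and $g_{0,\bar\vartheta}=\bg$ for $\bar\vartheta=(\ug,m,0,0)$.

We use the following results of \cite[Theorem~8.1 and Sections~4, 6, 11]{HHV}. The low energy part of (ii) rests on \cite{V2}.

\begin{thm}[H\"afner--Hintz--Vasy]\label{thm:HHV}
\leavevmode
\begin{enumerate}
\item Let $h$ be a smooth stationary solution of $D_{\bg}\Ric(h)=0$ which is a symbol of negative order. Then $h$ is the sum of a linearized Kerr metric and a Lie derivative $\pounds_V\bg$, with $V$ smooth, stationary and $o(\varrho)$.
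\item There is a stationary wave operator $\cL'$ which equals $2D_{\bg}\Ric$ on tensors whose trace reversal is divergence free, with the following property. In any strip $0<\operatorname{Im}\sigma\leq C$ its resolvent is holomorphic, and is bounded by a power of $|\sigma|+|\sigma|^{-1}$ between polynomially weighted Sobolev spaces of any large order. The same holds for $\Box_{\bg}$. (The Fourier transform is taken in a time function $t_*=t+O(\varrho)$.)
\end{enumerate}
\end{thm}

Let $\cL=D_{\bg}E$. The $17$ tensors $\pa_\vartheta g_{0,\vartheta}|_{\bar\vartheta}$ are linearly independent and real analytic. Fix $17$ functionals $\pi$, given by integration against test functions supported in $m<\varrho<2m$, which are dual to them. For stationary $h$ let $\|h\|_{C^j_\alpha}=\sum_{|\beta|\leq j}\sup\varrho^{|\beta|-\alpha}|\pa^\beta h|$.

\begin{lemma}\label{lemma:linear}
There are $p\geq10$ and $C_1$ such that the following hold.
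\begin{enumerate}
\item For smooth stationary $h$ with bounded support,
$$
\|h\|_{C^2_{3/4}}\les\|\cL h\|_{C^p_{-5/4}}+|\pi h|.
$$
\item For large $L$, and $h$ smooth on $\Omega=\{-L\leq t\leq0,\ m/2\leq\varrho\leq C_1L\}$,
$$
\sup_{t=0,\ \varrho\leq L}|h|\les L^p\big(\|\cL h\|_{W^{p,1}(\Omega)}+\|h\|_{W^{p,1}(\Omega\cap\{t\leq1-L\})}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Note first that $D_{\bg}\Gamma(\pounds_V\bg)_\beta=\bg_{\beta\lambda}\Box_{\bg}V^\lambda$.

(i) At infinity $\cL$ is a decaying perturbation of $-\frac12\Delta$, and $3/4$ is not an indicial root. On bounded sets we have the elliptic, radial point and hyperbolic estimates of \cite{V1}, \cite[Section~4]{HHV}, valid at all large Sobolev orders. So the estimate holds with an additional $L^2$ norm over a compact set on the right. By the usual compactness argument this term can be dropped if every smooth stationary solution of $\cL h=0$ which is a symbol of order $3/4$ is a combination of the $\pa_\vartheta g_{0,\vartheta}$.

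For such $h$, the components of $D\Gamma(h)$ decay and solve the scalar wave equation by \eqref{eq:Bianchi}. Thus they vanish, and $D\Ric(h)=0$. Since $\Delta h=O(\varrho^{-9/4})$, $h$ is a constant plus a symbol of order $-1/4$. We remove the constant using $\pa_Gg_{0,\vartheta}$. By Theorem~\ref{thm:HHV}(i), after subtracting a combination of the derivatives in $\mathfrak m,\mathfrak a$ we are left with $\pounds_V\bg$, with $V$ stationary and $o(\varrho)$. The gauge condition gives $\Box_{\bg}V^\lambda=0$, so $V$ is a translation.

(ii) After cutting off in $t$, and by finite speed of propagation, it suffices to consider the forward solution of $\cL h=f$, with $f$ supported in $t\geq-L$, $\varrho\les L$. We apply Theorem~\ref{thm:HHV}(ii) and Plancherel's theorem on $\operatorname{Im}\sigma=1/L$. This shows that forward solutions for $\cL'$ and $\Box_{\bg}$ with such sources are bounded in $t\leq0$, in any $C^j$ norm, by a power of $L$ times a higher norm of the source in $t\leq 0$. By \eqref{eq:Bianchi} this bounds $D\Gamma(h)$, and hence $D\Ric(h)$. Let $V$ be the forward solution of the vector wave equation which puts $h'=h+\pounds_V\bg$ in the gauge of Theorem~\ref{thm:HHV}(ii). Then $\cL'h'=2D\Ric(h)$ bounds $h'$. Finally $\bg_{\beta\lambda}\Box_{\bg}V^\lambda=D\Gamma(h')_\beta-D\Gamma(h)_\beta$ bounds $V$, and thus $h$.
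\end{proof}

\subsection*{Switching on the interaction}
We need a solution which varies slowly and satisfies the constraints exactly. To produce it we start at a negative time with black holes which are screened from each other by shells of negative mass. We then remove the shells slowly, sending their energy and momentum away faster than light. This auxiliary matter has no physical meaning, and it is gone from the region of interest by $t=0$. Its transport inside cones is suggested by the conic solution operators used in \cite{MOT}.

All cutoffs below are chosen to be Gevrey of every order $s>1$. This class is preserved by composition and by solving ordinary differential equations. We call its $\ep$-independent members \emph{fixed functions}.

Choose $c_1$ so that the closed balls $B(q_a(0),2c_1)$ are disjoint. Let $\psi$ be a cutoff equal to $1$ on $B(0,c_1/2)$ and supported in $B(0,c_1)$. From any point other than the $q_a(0)$ there is a ray missing all of them. So there are a finite partition of unity $\psi_i$ on $\bigcup_a\{c_1/4\leq|x-q_a(0)|\leq2c_1\}$, narrow open convex cones $\mathcal K_i$, and a small $c_0>0$, such that $\supp\psi_i+\mathcal K_i$ has distance at least $10c_0$ from every $q_a(0)$. We also require $|q_a-q_b|>10c_0$ on $[0,\tau_*]$.

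Let $\tau_0>0$ be small, and let $\chi(\tau)$ equal $1$ for $\tau\leq-2\tau_0$ and $0$ for $\tau\geq-\tau_0$. Given uniform motions $q_a^0(\tau)$ with data close to $(q(0),q'(0))$, put
$$
\cU_\sh(\tau,x)=-\sum_bm_b\frac{1-\psi(x-q_b^0(\tau))}{|x-q^0_b(\tau)|},
$$
\begin{equation}\label{eq:force}
\mathcal F_a(\tau,\zeta)=\nabla_x\Big(\sum_{b\neq a}\frac{m_b}{|x-\zeta_b|}+\chi(\tau)\cU_\sh(\tau,x)\Big)\Big|_{x=\zeta_a}.
\end{equation}
For $-3\tau_0\leq\tau\leq-2\tau_0$, $q^0$ solves $\zeta_a''=\mathcal F_a(\tau,\zeta)$. Continue this solution to $\tau=0$. Its data there depend continuously on those of $q^0$, and differ from them by $O(\tau_0)$. By Brouwer's theorem we can choose $q^0$ so that they equal $(q(0),q'(0))$. From now on $q$ denotes the resulting solution of $q_a''=\mathcal F_a(\tau,q)$ on $[-3\tau_0,\tau_*]$. For small $\tau_0$, both $q_a$ and $q_a^0$ stay within $c_0$ of $q_a(0)$ when $\tau\leq0$.

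With $y=x-dq_a^0(t/T)$ and $v_a^0=\ep(q_a^0)'$ in the $a$th term, set
$$
g_0=\ug+\sum_a\psi(y/d)\big(g_{v_a^0,\bar\vartheta_a}(y)-\ug\big).
$$
Then $\Ein(g_0)=O(d^{-3})$ and $\Gamma(g_0)=O(d^{-2})$ are supported in the shells where $\nabla\psi\neq0$, and
\begin{equation}\label{eq:shell}
E(g_0)=-d^{-3}\big((\Delta\cU_\sh)(\tau,x/d)I+O(\ep)\big).
\end{equation}
For each $i$ choose a basis $V_{ij}=(1,e_{ij})$, $j=1,\dots,4$, of $\RR^4$, with $e_{ij}\in\mathcal K_i$ of large fixed length. The unknowns are $g$ and functions $w_{ij}$. With $W_i=\sum_jw_{ij}V_{ij}\otimes V_{ij}$, the equations are
\begin{equation}\label{eq:system}\begin{aligned}
E(g)+\pa_{(\alpha}\big(\chi\Gamma_{\beta)}(g_0)\big)&=\mathsf G_g\Big(\chi\Ein(g_0)+\sum_iW_i\Big),\\
\operatorname{div}_gW_i&=-\psi_i(x/d)\operatorname{div}_g(\chi\Ein(g_0)).
\end{aligned}\end{equation}
Here $\Ein(g_0)$ has upper indices, and $\mathsf G_g$ lowers indices and reverses the trace using $g$. The second line is a system of transport equations for $w_{ij}$ along $V_{ij}$, coupled through the Christoffel symbols. Thus \eqref{eq:system} is equivalent to a symmetric hyperbolic system.

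We start at $t_-=-3\tau_0T$ with $g=g_0$, $w=0$, which is a solution until $t=-2\tau_0T$. The tensor $W_i$ is supported in $x/d\in\supp\psi_i+\mathcal K_i$. If the $e_{ij}$ are long enough, it vanishes for $t\geq0$, $|x|\leq10(R_*+2\tau_*)T$. The total source $\chi\Ein(g_0)+\sum W_i$ is divergence free. So by \eqref{eq:Bianchi}, $\Gamma(g)-\chi\Gamma(g_0)$ solves a homogeneous linear wave system, and it vanishes. \emph{Hence $\Ric(g)=0$ and $\Gamma(g)=0$ away from the auxiliary matter.}

\subsection*{Comoving coordinates}
Let $\cC_a$ be an $\RR^3$-valued functional, given by test functions supported in $m_a<|y|<2m_a$, with $\cC_a(\xi\cdot\pa\bg_a)=\xi$ for $\xi\in\RR^3$. We define $z_a(t)$ by $z_a(t_-)=dq_a(-3\tau_0)$ and
\begin{equation}\label{eq:center}
\frac{d}{dt}\cC_a\big(g(t,z_a(t)+\cdot)\big)=0.
\end{equation}
We write $v_a=\dot z_a$ and $\zeta_a=z_a/d$, and solve \eqref{eq:system} in $|x-z_a(t)|\geq m_a/2$. As long as $g$ is close to $\bg_a$ near these boundaries and $v_a$ is small, they are spacelike future boundaries, which the auxiliary matter does not meet. So the solution can be continued, by extending the data inward and using the implicit function theorem for $z_a$, as long as its Sobolev norm of a fixed large order stays bounded.

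Let $\chi_1$ be $1$ on $B(0,3c_0)$ with support in $B(0,4c_0)$, and let $\chi_2$ be $1$ on $B(0,2c_0)$ with support in $B(0,3c_0)$. Let $\varphi_\tau$ be the flow of $\sum_a\chi_1(x-q_a(\tau))q_a'(\tau)$, starting at $\tau=-3\tau_0$. With $y_a=z_a(t_-)$ set
$$
\Phi(t,y)=d\varphi_\tau(y/d)+\sum_a\chi_2\Big(\frac{y-y_a}{d}\Big)\big(z_a(t)-dq_a(\tau)\big).
$$
This is the identity within distance $2c_0d$ of the auxiliary matter. In the \emph{rigid zones} $|y-y_a|\leq2c_0d$ it is a translation. When working in one of these we drop the index $a$ and write $y$ for $y-y_a$, so that $x=z(t)+y$. Finally let
$$
U(t,y)=g(t,\Phi(t,y)),\qquad u=U-\ug-\sum_a\chi_2\Big(\frac{y-y_a}d\Big)\big(\bg_a(y-y_a)-\ug\big).
$$
The entries of $U$ are still the components in the coordinates $(t,x)$. We write $D$ for $\pa_t$ at fixed $y$. In a rigid zone $\pa_t=D-v\cdot\pa_y$ and $u=U-\bg$.

\section{Gevrey algebra}\label{sec:algebra}
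With $p$ as in Lemma~\ref{lemma:linear}, put
$$
\kappa=\frac1{100p},\qquad\eta=\ep^{\kappa/8},\qquad A=\eta^{-1/100}.
$$
We then choose, in this order, a large Sobolev order $M$, a large integer $j_0$, a small $\delta>0$, a small $\rho_0>0$, a large $K$, and finally $\ep$. Set
$$
s=1+\delta,\qquad\Lambda=\ep^{-4\delta},\qquad\mu=\Lambda^{-2},\qquad n_*=2\lceil T\rceil,
$$
$$
\rho=\rho(t)=\rho_0e^{-K(t-t_-)/T},\qquad\sigma_k=(k+1)^s/T,\qquad\gamma_k=Kk/T.
$$
We take $\delta$ so small that each power of $\Lambda$ occurring below is negligible compared to each positive power of $A$ occurring. Note that $k^\delta\leq\Lambda$ for $k\leq n_*+1$. Constants in $\les$ may depend on all the choices except $\ep$. Constants written as $C$, and those in $O(\rho)$, do not depend on $K$ or $\rho_0$. We write $\log$ for $|\log\ep|$.

For a function of $t$, or of $(t,y)$, let
$$
[f]_k=\frac{\rho^k}{k!^s}|(TD)^kf|,\qquad|f|_n=\sum_{k\leq n}[f]_k.
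$$
Then
\begin{equation}\label{eq:rules}
[Df]_k=\rho^{-1}\sigma_k[f]_{k+1},\qquad[fh]_k\leq\sum_i\binom ki^{-\delta}[f]_i[h]_{k-i}.
\end{equation}
Thus $|f|_n$ is a Banach algebra norm on the truncated Taylor series $f(t+TX)=\sum_{k\leq n}f_kX^k$, namely $\|f\|_\rho=\sum\rho^kk!^{-\delta}|f_k|$. In particular analytic functions can be applied to elements close to constants, with the usual Taylor estimates, uniformly in $n$. For a fixed function of $\tau$ the terms with $k\geq1$ sum to $O(\rho)$. We need two further facts; the first is standard, cf.\ \cite[Appendix~A]{MS}.

\begin{lemma}\label{lemma:algebra}
\leavevmode
\begin{enumerate}
\item If a series $\theta$ has no constant term and $\|\theta\|_\rho\leq\rho'$, then $\|f\circ\theta\|_\rho\leq\|f\|_{\rho'}$.
\item Let $i\in\{1,2\}$. Suppose that $f_k\geq0$ and $\sum_{k\leq n}f_k\leq a+a'\min(1,\sigma_n)^i$ for all $n\leq n_*$. Then for $0\leq\ell\les T$,
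$$
\sum_{k\leq n_*}e^{-\gamma_k\ell/2}f_k\les a+a'\big(\Lambda/\langle\ell\rangle\big)^i.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $k_1,\dots,k_j\geq1$ we have $j!\,k_1!\cdots k_j!\leq(k_1+\dots+k_j)!$. So $\|\theta^j\|_\rho\leq j!^{-\delta}\|\theta\|_\rho^j$, which gives (i). For (ii), summation by parts writes the left side as an average of the partial sums with respect to a geometric distribution in $n$ with mean $O(T/\ell)$. Now use $\sigma_n\leq\Lambda(n+1)/T$.
\end{proof}

We next include spatial derivatives. Let
$$
r=\min\Big(\ep^{-5/2},\max\big(1,\min_a|y-y_a|\big)\Big),\qquad\lambda_n=\max\big(1,\min(r,d,\sigma_n^{-1})\big).
$$
The length $\lambda_n$ describes the transition from $r\ll\sigma_n^{-1}$ to $r\gtrsim\sigma_n^{-1}$. At a point $(t,y)$, with $\pa=(D,\pa_y)$, put
$$
\|f\|_{H^l_\lambda}=\sum_{|\beta|\leq l}\lambda^{|\beta|-3/2}\|\pa^\beta f(t)\|_{L^2(B(y,c_0\lambda))},
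$$
the ball being intersected with our domain. For large $l$ this is an algebra norm up to a constant, and by Sobolev embedding it controls the norms with smaller $\lambda$.

Near the horizons we also need many radial derivatives. Let $Y$ be $-\pa_\varrho$, $\varrho=|y-y_a|$, multiplied by a radial cutoff which is $1$ for $\varrho\leq2m_a$ and $0$ for $\varrho\geq3m_a$. For $\alpha=(k,j)$ write $Z^\alpha=(TD)^k(\mu Y)^j$ and $\varpi_\alpha=\rho^k(k!j!)^{-s}$, and set
$$
\|f\|_{n,l}=\sum_{k\leq n}\varpi_{k,0}\|(TD)^kf\|_{H^l_{\lambda_n}},\qquad
\|f\|_{*,l}=\sum_{|\alpha|\leq n_*}\varpi_\alpha\|Z^\alpha f\|_{H^l_1}.
$$
These are algebra norms up to a constant as well. With
$$
\omega=\min(\eta,A/r),
$$
\emph{our bootstrap assumption} on an interval $[t_-,t_1]$, $t_1\leq\tau_*T$, is
\begin{equation}\label{eq:boot}\begin{gathered}
\|u\|_{n,M}\leq\omega\quad(n\leq T),\qquad\|u\|_{*,M}\leq\omega,\\
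|v|_{n_*}\leq\eta,\qquad|\zeta-q|_{n_*}\leq A^{-1}.
\end{gathered}\end{equation}
Since $\lambda_n=1$ for $n>T$, the first bound then holds for all $n\leq n_*$. For $t\leq-2\tau_0T$ we have $\zeta=q$, and $u$ is $O(\ep/r)$ in the rigid zones, $O(1/d)$ elsewhere, and supported in $|y|\les d$. So there \eqref{eq:boot} holds with an additional factor $o(1)$.

From now on we assume \eqref{eq:boot}. Let $P$ be the second order part of $g^{\mu\nu}\pa_\mu\pa_\nu$ in the coordinates $(t,y)$.

\begin{lemma}\label{lemma:basic}
For $n\leq n_*$ the following hold.
\begin{enumerate}
\item $|\pa_t^iv|_n\les\eta\min(1,\sigma_n)^i$ for $i\leq M$.
\item $\|E(g)-\chi E(g_0)\|_{n,M-1}\les\ep d^{-3}\Theta$, where $\Theta=1_{S_1}+\ep1_{S_2}+\ep^2$, and $S_1$, resp.\ $S_2$, is an $O(d)$-neighborhood of finitely many lines, resp.\ planes.
\item $\|Pu\|_{n,M-1}\les\omega\lambda_n^{-2}$ and $\|Pu\|_{*,M-1}\leq C\omega$. Near the black holes $C$ is also independent of $j_0$ and $\delta$.
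\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\sigma_n\leq1$ this follows from \eqref{eq:rules}. In general, solve $E(g)=0$ for $D^2U$ in a rigid zone. The result is $\dot v\cdot\pa_yU$, plus terms $a(U,v)\pa_y\pa U$, plus a function of $(U,\pa U,v)$. By \eqref{eq:center}, $\cC(D^2U)=0$. After an integration by parts this expresses $\dot v$ as an analytic functional of $(u,\pa u,v)$ on $\varrho\leq2m$, which vanishes at $0$. The claim follows by induction on $i$.

(ii) By \eqref{eq:system} it suffices to prove this bound for $w$. Near the auxiliary matter $D=\pa_t$ and $r\gtrsim d$. The Christoffel symbols there have $\|\cdot\|_{n',M-1}$ norm $\les Ar^{-1}(d^{-1}+\min(1,\sigma_{n'}))$ for every $n'$. Integrate the transport equation for $(TD)^kw_{ij}$ along $V_{ij}$, translating the balls. A source at time $t-\ell$ is damped by $e^{-\gamma_k\ell}$ because $\rho$ decreases. By Lemma~\ref{lemma:algebra}(ii), multiplication by a Christoffel symbol followed by this integration has norm
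$$
\les\int_0^{O(T)}\frac Ar\Big(\frac1d+\frac\Lambda{\langle\ell\rangle}\Big)\,d\ell\les A\ep^{3/2}\ll\ep.
$$
The source consists of $\pa_t\chi\,\Ein(g_0)$, which acts for a time $O(d)$, and of Christoffel symbols times $\Ein(g_0)$. Hence $\|w\|_{n,M-1}\les\ep d^{-3}$. Let $S_1$ contain all lines through the shells with directions $e_{ij}$, and let $S_2$ contain all such lines through $S_1$, in both cases with a margin $O(d)$. Off $S_1$ only the coupling terms contribute, so we gain a factor $\ep$. Off $S_2$ the characteristics avoid $S_1$, so we gain another.

(iii) In a rigid zone subtract the equation for $\bg$ from \eqref{eq:E}. Then $Pu$ is an analytic function of $(u,\pa u,v,\dot v)$ vanishing at $0$, and by (i) its norm is
$$
\les(\omega+\eta)r^{-3}+(\omega+\eta)\lambda_n^{-1}(r^{-2}+\omega\lambda_n^{-1}).
$$
This suffices since $\eta/r\leq\omega$. Elsewhere there are three more kinds of terms. Those containing $\pa^2\Phi=O(\lambda_n^{-1})$ are $O(\omega\lambda_n^{-2})$. The cutoffs and shells give $O(d^{-3})$ in $r\sim d$, which is $o(\omega d^{-2})$. The source in (ii) is also $o(\omega d^{-2})$.
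\end{proof}

The core of the proof is the following pointwise estimate.

\begin{prop}\label{prop:key}
For $n\leq3T/2$,
$$
|u|_n\les\min(\eta^2,r^{-1})\leq\omega/A,\qquad|v|_n\les\eta^2.
$$
Moreover $|\zeta-q|_{n_*}+|v/\ep-q'|\les\eta^{1/5}$.
\end{prop}

We prove it in Sections~\ref{sec:normal}--\ref{sec:high}, after showing that it closes the bootstrap.

\section{Regularity estimates}\label{sec:regularity}

\begin{prop}\label{prop:close}
Given Proposition~\ref{prop:key}, the bounds \eqref{eq:boot} hold with their right hand sides halved. Consequently the solution exists, and satisfies \eqref{eq:boot}, up to $t=\tau_*T$.
\end{prop}

\begin{proof}
For $\zeta$ this is immediate. For $v$ we add that $\sum_{k>T}[v]_k\les T^{-\delta}|\dot v|_{n_*}=o(\eta)$, by \eqref{eq:rules} and Lemma~\ref{lemma:basic}(i). It remains to treat $u$ for $t\geq-2\tau_0T$. Write $e_\alpha=\varpi_\alpha\|Z^\alpha u\|_{H^M_\lambda}$, and let $e_\alpha^+$ be the same with $M+1$ in place of $M$.

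\emph{Commutators.} Let $P_0$ be obtained from $P$ by setting $u=0$, $\pa_y\Phi=\varphi_\tau'$ (the spatial Jacobian) and $\pa_t\Phi=0$. In a rigid zone $P_0=\Box_{\bg}$. In our norms the coefficients of $P-P_0$ are $O(\eta)$ in the rigid zones and $O(A^{-1})$ elsewhere. We have
\begin{equation}\label{eq:comm}
PZ^\alpha u=Z^\alpha Pu-\sum_{0\neq\alpha'\leq\alpha}\binom\alpha{\alpha'}P^{(\alpha')}Z^{\alpha-\alpha'}u,
\end{equation}
where the iterated commutators $P^{(\alpha')}$ are of second order, and
$$
\varpi_\alpha\binom\alpha{\alpha'}=\binom\alpha{\alpha'}^{-\delta}\varpi_{\alpha'}\varpi_{\alpha-\alpha'}.
$$
Let $c_{\alpha'}$ be $\varpi_{\alpha'}$ times the $H^{M-1}_\lambda$ norm of the coefficients of $P^{(\alpha')}$. Then $\sum_{\alpha'\neq0}c_{\alpha'}=O(\rho)$. In a rigid zone this sum is $\les\mu$, and it is $\les\mu^2+\eta\les\mu^2$ once the term $\mu[Y,P_0]$ is removed from $P^{(0,1)}$.

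\emph{An elliptic estimate.} For $f$ cut off to a ball of radius comparable to $\lambda$,
\begin{equation}\label{eq:ell}
\|f\|_{H^{M+1}_\lambda}\leq C\big(\lambda^2\|P_0f\|_{H_\lambda^{M-1}}+\lambda\|Df\|_{H_\lambda^M}+\|Yf\|_{H_\lambda^M}+\|f\|_{H_\lambda^M}\big).
\end{equation}
Indeed, the spatial part of $P_0$ is elliptic outside the sets $\varrho\leq3m/2$. In $\varrho\leq2m$ all derivatives containing $D$ or $\pa_\varrho$ appear on the right, and the angular ones are recovered from \eqref{eq:box}.

Apply \eqref{eq:ell} to a cutoff times $Z^\alpha u$, and sum over a set of indices $|\alpha|<n_*$ which is closed under decreasing $k$ or $j$. We take either $\lambda=1$, or $\lambda=\lambda_n$ and $k\leq n$. Commutators with the cutoff are of lower order. The terms from $P-P_0$ and from the sum in \eqref{eq:comm} are absorbed when $\rho_0$ is small. With Lemma~\ref{lemma:basic}(iii) we obtain
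\begin{equation}\label{eq:ellsum}
\sum e_\alpha^+\les\omega+\sum\big(\lambda\rho^{-1}\sigma_ke_{k+1,j}+\mu^{-1}(j+1)^se_{k,j+1}\big),
\end{equation}
with slightly larger balls on the right. For $\lambda=1$ the constant is independent of $K$.

\emph{The indices $k\leq T$, $j<j_0$.} For $k\leq n\leq3T/2$, $j<j_0$ and $\lambda=\lambda_n$, the right side of \eqref{eq:ellsum} is $\les\omega/\mu$. By Proposition~\ref{prop:key}, $|\lambda_n^iD^iu|_n\les\Lambda^M\omega/A$ for $i\leq M$ and $n\leq3T/2-M$. We interpolate between $L^1$ and $H^{M+1-i}$ on each ball, and use H\"older's inequality in $k$. This gives $\sum_{k\leq n}e_{k,0}\les A^{-\theta}\omega$ for some $\theta=\theta(M)>0$.

On $\supp Y$ the $H^M$ norm of $Z^{k,j}u$ controls the $L^1$ norm of $Z^{k,j+1}u$. We may therefore repeat the argument $j_0$ times, reducing $\theta$ and lowering $n$ by $M$ each time. As $\delta$ was chosen after $M$ and $j_0$, the total contribution of $k\leq T$, $j<j_0$ is $o(\omega)$. In particular this improves the first bound of \eqref{eq:boot}.

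For the other indices we take $\lambda=1$ and use energy estimates on truncated backward cones of unit height, with the multiplier $-\nabla^gt$. The lateral and inner boundaries contribute with a favorable sign. We replace $e_\alpha$ by the equivalent quantity formed from the energies, including $L^2$ norms, of $\pa^\beta Z^\alpha u$, $|\beta|\leq M-1$, on the sections of the cone. The weight $\varpi_\alpha$ contributes $-\gamma_ke_\alpha$ to $\dot e_\alpha$. The lower order terms in the energy identity, the commutators $[P,\pa^\beta]$ and the terms $Z^\alpha Pu$ contribute at most $C\omega$ after summation. What is left is the sum in \eqref{eq:comm}.

\emph{The indices $k>T$, away from $\supp Y$.} For $0<k'<k$ we have $\binom k{k'}^{-\delta}\leq T^{-\delta}$. Also $\sum c_{\alpha'}\leq C\rho$, while \eqref{eq:ellsum} gives $\sum e^+_\alpha\leq C\rho^{-1}T^\delta\omega$ and $e_0^+\leq C\omega$. So the commutators contribute $C\omega$ as well. Since $\gamma_k>K$,
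$$
\frac d{dt}\sum_{k>T}e_{k,0}\leq-K\sum_{k>T}e_{k,0}+C\omega.
$$
After unit time the sum is at most $C\omega/K$, which is as small as we need.

\emph{The indices with $k>T$ or $j\geq j_0$, near a black hole.} Take a cone all of whose sections contain $\varrho\leq4m$, and put $\mathcal S=\omega+\sum je_{k,j}$. By \eqref{eq:ellsum}, $\sum_{|\alpha|<n_*}e_\alpha^+\les\Lambda\mu^{-1}\mathcal S$. Hence all commutator terms other than
$$
-j\mu[Y,P_0]f,\qquad f=Z^{k,j-1}u,
$$
contribute $\les\Lambda\mu\,\mathcal S=o(\mathcal S)$. The remaining term has a sign; this is the red-shift effect \cite{DR}. To see it, let
$$
B=\|Df\|_{H^M}+\|P_0f\|_{H^{M-1}}+\|f\|_{H^M},
$$
with norms on $\varrho\leq4m$, and let $e=\|Yf\|_{H^M}$ and $a=\|\pa_\varrho^2f\|_{H^{M-1}(\varrho\leq2m)}$. By ellipticity $B$ controls $f$ in $H^{M+1}(2m\leq\varrho\leq3m)$. In $\varrho\leq2m$, $a+B$ controls $\Delta_{\mathbb S^2}f$ by \eqref{eq:box}, and hence the mixed derivatives by interpolation. Thus $a\leq Ce$ and $e\leq C(a+B)$. Moreover, by \eqref{eq:box}, in $\varrho\leq2m$ we have
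$$
-\pa^\beta[Y,P_0]f=2\varrho\,\sr^{-2}\pa^\beta\pa_\varrho^2f+O_{L^2}(B),
$$
$$
(-\nabla^gt)\pa^\beta Yf=4m^2\sr^{-2}\pa^\beta\pa_\varrho^2f+O_{L^2}(B+\eta e).
$$
In the derivative of the energy of a function $h$, the product $Ph\cdot(-\nabla^gt)h$ appears with a negative coefficient. So the term in question contributes at most
$$
j\mu^2(-c'a^2+CeB+C\eta e^2)\leq j\mu^2(-c''e^2+CeB),
$$
where $c',c''>0$ depend only on $m$ and $M$. As $j\varpi_{k,j}\leq\varpi_{k,j-1}$, its contribution to $\dot e_\alpha$ is at most $-c''je_\alpha+C\mu\varpi_{k,j-1}B$, with a new $c''$. By \eqref{eq:comm}, the last terms sum to $\les\mu(\Lambda\omega+\mu\sum e_\alpha^+)=o(\mathcal S)$.

We now sum over the indices under consideration. The others contribute at most $Cj_0\omega$ to $\mathcal S$. Taking $K\geq c''j_0$, we find
$$
\frac d{dt}\sum e_\alpha\leq-\sum(\gamma_k+c''j)e_\alpha+C\omega+o(\mathcal S)\leq-\frac{c''j_0}2\sum e_\alpha+C\omega,
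$$
with $C$ independent of $j_0$ and $\delta$. After unit time the sum is at most $C\omega/j_0$. Choosing $j_0$ large finishes the proof.
\end{proof}

\section{Normal operators}\label{sec:normal}
We begin the proof of Proposition~\ref{prop:key} with the model at infinity, the flat wave operator $\Box=-\pa_t^2+\Delta_x$. Suppose that $\tilde u$ vanishes near $t=t_-$. In comoving coordinates Kirchhoff's formula reads
\begin{equation}\label{eq:Kirchhoff}
\tilde u(t,y)=-\frac1{4\pi}\int\mathsf k\,\big(\Box\tilde u\cdot\det\pa_y\Phi\big)(t',y')\,dy',\qquad\mathsf k=\frac1{|\Xi|-\Xi\cdot b(t',y')}.
\end{equation}
Here $b=\pa_t\Phi$, $\Xi=\Phi(t,y)-\Phi(t',y')$, and the retarded time $t'=t-\ell$ is determined by $\ell=|\Xi|$, so that $\ell\sim|y-y'|$. The next lemma says that the decrease of $\rho$ compensates for the Doppler effect.

\begin{lemma}\label{lemma:retard}
Fix $y\neq y'$, and regard $t'$ and $\mathsf k$ as functions of $t$. For large $K$ and $n\leq n_*$,
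$$
|f\circ t'|_n\leq\sum_{k\leq n}e^{-\gamma_k\ell/2}[f]_k(t'),\qquad
\Big|\mathsf k-\frac1{|\Phi(t,y)-\Phi(t,y')|}\Big|_n\les\frac\eta\ell,\qquad|\mathsf k|_n\les\frac1\ell.
$$
\end{lemma}

\begin{proof}
Write $t'(t+TX)=t'+T\theta(X)$. Then $\theta$ is the unique series without constant term satisfying $\theta=X-(|\Xi(X)|-\ell)/T$, where
\begin{align*}
\Xi(X)={}&\Phi(t+TX,y)-\Phi(t+TX,y')\\
&+\big(\ell+T(X-\theta)\big)\int_0^1b\big(t'+\varsigma\ell+T(\theta+\varsigma(X-\theta)),y'\big)\,d\varsigma.
\end{align*}
By \eqref{eq:boot}, $|b|_n\les\eta$, and the non-constant part of the first line has norm $O(\rho)\ell$. Suppose that $\|\theta-X\|_\rho\leq C_0\rho\ell/T$ and $K\geq2C_0$. Then
$$
\|\theta+\varsigma(X-\theta)\|_\rho\leq\rho\big(1+C_0(1-\varsigma)\ell/T\big)\leq\rho(t'+\varsigma\ell),
$$
so by Lemma~\ref{lemma:algebra}(i) the second line has norm $\les\eta\ell$. Thus $\||\Xi(X)|-\ell\|_\rho\leq C\rho\ell$, with $C$ independent of $C_0$. For $C_0\geq C$, Brouwer's theorem shows that $\theta$ indeed lies in the assumed ball. In particular $\|\theta\|_\rho\leq\rho(t')e^{-K\ell/(2T)}$, which gives the first estimate. The others follow from the formula for $\Xi(X)$.
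\end{proof}

Define the Newtonian potential, evaluated at $x=\Phi(t,y)$, by
$$
\cU=\sum_a\frac{m_a}{|x-z_a|}+d^{-1}\chi(\tau)\cU_\sh(\tau,x/d).
$$

\begin{prop}\label{prop:outer}
For $t\geq-2\tau_0T$, $r\geq\eta^{-1}$ and $n\leq n_*$ we have $|U-\ug|_n\les r^{-1}$. If also $|y|\leq d/\eta$, then
$$
|U-\ug-2\,\cU I|_n\les\eta^{1/3}r^{-1}.
$$
\end{prop}

\begin{proof}
Let $\tilde u=\tilde\chi(\tau)\chi_0(y)(U-\ug)$. Here $\tilde\chi$ vanishes near $-3\tau_0$ and is $1$ for $\tau\geq-5\tau_0/2$, while $\chi_0$ vanishes where $\varrho\leq2m_a$ and is $1$ outside the sets $\varrho\leq3m_a$. The function $\tilde u$ is supported in $|y|\les T$. Put $\bar f_a=\Delta(\chi_0(\bg_a-\ug))$, using only the $a$th cutoff. Then $\bar f_a=O(\varrho^{-4})$ and $\int\bar f_a=-8\pi m_aI$. By \eqref{eq:E}, \eqref{eq:shell} and Lemma~\ref{lemma:basic},
$$
\Box\tilde u=\tilde\chi\Big(\sum_a1_{\varrho\leq c_0d}\,\bar f_a+2\chi d^{-3}\Delta\cU_\sh I\Big)+f,\qquad
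|f|_n\les A^2\omega r^{-1}\lambda_n^{-2}+\ep d^{-3}\Theta.
$$
Indeed, $\Box g+2E(g)$ is quadratic in $g-\ug$ with two derivatives, and in a rigid zone its difference from the Schwarzschild value contains a factor $u$, $v$ or $\dot v$. The derivatives of $\tilde\chi$ fall where $g=g_0$, and give smaller terms.

We insert $f$ in \eqref{eq:Kirchhoff} and apply Lemmas~\ref{lemma:retard} and \ref{lemma:algebra}(ii). Writing $r'$ for the value of $r$ at $y'$, and using $\omega\leq A\eta^{1/2}r^{-1/2}$ for the first term, we obtain the bound
$$
\int_{|y'|\les T}\Big(A^3\eta^{1/2}\frac{1_{r'\leq d}}{r'^{7/2}}+\frac{A^3}{r'^2d^2}+\frac{A^3\Lambda^2}{r'^2\langle y-y'\rangle^2}+\frac{\ep\Theta}{d^3}\Big)\frac{dy'}{|y-y'|}.
$$
The four terms are at most constant multiples of
$$
A^3\eta^{1/2}r^{-1},\qquad A^3\ep^3,\qquad A^3\Lambda^2r^{-2}\log,\qquad\ep^3\log.
$$
Each is $\les\eta^{1/3}/r$, since $\eta^{-1}\leq r\leq\ep^{-5/2}$.

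On the support of the explicit terms $\det\pa_y\Phi=1$, and by Lemma~\ref{lemma:retard} they contribute $O(1/r)$. If $|y|\leq d/\eta$, then $\tilde\chi=1$ at the relevant retarded times, and the retardation changes the shell term by a relative amount $\les\ep/\eta$. Replacing $\mathsf k$ by the Newtonian kernel costs $O(\eta/r)$. Replacing $\bar f_a$ by a point mass then costs $O(r^{-2}\log+d^{-1}r^{-1})$. This leaves $2\,\cU I$.
\end{proof}

The second model is the zero energy operator in a rigid zone. Let $n_1$ be the largest integer with $\sigma_{n_1}\leq\ep^\kappa$, and for $n\leq n_1$ put
$$
R_n=\min(c_0d,\sigma_n^{-1})\gtrsim\sigma_n^{-2/3}.
$$
In $|y|\leq2R_n$ we have $\lambda_{n+2}\sim r$. By the analytic implicit function theorem there is a unique $\vartheta(t)$ near $\bar\vartheta$ such that
$$
h=U-g_{v,\vartheta}\qquad\text{satisfies}\qquad\pi h=0,
$$
and $|\vartheta-\bar\vartheta|_{n_*}\les\eta$.

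\begin{prop}\label{prop:inner}
For $n\leq n_1$, $|y|\leq R_n$ and $|\beta|\leq2$,
$$
|\pa_y^\beta h|_n\les\eta^{1/2}\sigma_nr^{3/4-|\beta|},\qquad|G-\ug|_n\les A\sigma_n^{1/2}.
$$
\end{prop}

\begin{proof}
Write $R=R_n$, $\sigma=\sigma_n$. Let $E_v$ be the stationary operator obtained from $E$ by replacing $\pa_t$ by $-v\cdot\pa_y$, with $v$ frozen. Then $E_v(g_{v,\vartheta})=0$, while $E_v(U)$ is a sum of terms containing $D^2U$, $D\pa_yU$, $\dot v\,\pa_yU$ or $DU\,\pa U$. Hence in $|y|\leq2R$,
$$
|E_v(U)|_n\les\sigma\omega/r\les\sigma A\eta^{3/4}r^{-5/4},
$$
and the same holds after applying up to $p$ derivatives $r\pa_y$. The difference $E_v(U)-E_v(g_{v,\vartheta})-\cL h$ is $r^{-2}$ times a second order operator in $r\pa_y$, with coefficients $O(\eta)$, applied to $h$. On $R\leq|y|\leq2R$, $h$ and its $r\pa_y$ derivatives are $\les A/R+|G-\ug|_n$.

Let $H$ be $h$ times a cutoff at scale $R$ which is $1$ on $|y|\leq R$, and set
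$$
\cN_j=\sum_{k\leq n}\varpi_{k,0}\|(TD)^kH\|_{C^j_{3/4}}.
$$
Apply Lemma~\ref{lemma:linear}(i) to each $(TD)^kH$ at fixed time. Interchanging the sum in $k$ with the supremum over dyadic annuli costs a logarithm, so
$$
\cN_2\les(\sigma A\eta^{3/4}+\eta\,\cN_{p+2})\log+R^{-3/4}\big(A/R+|G-\ug|_n\big).
$$
We have $\cN_{M-2}\les1$. So if $M$ is large enough in terms of $p$, interpolation gives $\cN_{p+2}\les\eta^{-1/2}\cN_2+\ep^4$, and this term can be absorbed. Evaluating $h$ at $|y|=R'\leq R$ gives
\begin{equation}\label{eq:G}
|G-\ug|_n\les A/R'+R'^{3/4}\cN_2.
\end{equation}
With $R'$ a small fixed multiple of $R$, this absorbs the last term. Finally $R^{-7/4}\les\sigma^{7/6}\leq\sigma\eta$. So $\cN_2\les\eta^{1/2}\sigma$, and \eqref{eq:G} with $R'=\sigma^{-1/2}$ bounds $G$.
\end{proof}

\section{Zero energy nullspace and Newton's law}\label{sec:zero}
We now control the parameters. For position and velocity we use the surface integrals of \cite{EIH}, in the form of Landau and Lifshitz \cite[\S96]{LL}; see also \cite{TH}. Let
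$$
H^{\mu\alpha\nu\beta}=|\det g|(g^{\mu\nu}g^{\alpha\beta}-g^{\alpha\nu}g^{\mu\beta}),\qquad16\pi\,\mathfrak t^{\mu\nu}=\pa_\alpha\pa_\beta H^{\mu\alpha\nu\beta}.
$$
Then $\mathfrak t$ is symmetric and $\pa_\mu\mathfrak t^{\mu\nu}=0$ identically. Where $\Ric(g)=0$, $\mathfrak t$ is a quadratic form in $\pa g$ with coefficients analytic in $g$. With integrals over $|x-z(t)|=R\leq c_0d$, with unit normal $\nu$, put
$$
\cP_R^\mu=\frac1{16\pi}\oint\pa_\alpha H^{\mu\alpha0j}\nu_j,\qquad
Q_R^i=\frac1{16\pi}\oint\big(y^i\pa_kH^{0k0j}-H^{0i0j}\big)\nu_j.
$$
If $g$ is filled in arbitrarily inside the sphere, these are the integrals of $\mathfrak t^{\mu0}$ and $y^i\mathfrak t^{00}$ over the ball. Therefore
\begin{equation}\label{eq:balance}\begin{aligned}
\dot\cP_R^\mu&=-\oint(\mathfrak t^{\mu j}-\mathfrak t^{\mu0}v^j)\nu_j,\\
\dot Q_R^i&=\cP_R^i-v^i\cP_R^0-\oint y^i(\mathfrak t^{0j}-\mathfrak t^{00}v^j)\nu_j.
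\end{aligned}\end{equation}

\begin{lemma}\label{lemma:momentum}
For $n\leq n_1$ and $\cP=\cP_{R_n}$,
$$
|\cP^i-v^i\cP^0|_n\les A^2\sigma_n^{1/2},\qquad|\cP^0-m|_n+|v|_n\les A^2\sigma_n^{1/3}.
$$
\end{lemma}

\begin{proof}
In $|y|\leq R_n$ we have $|\mathfrak t|_n\les A^2r^{-4}$. So for $R\leq R_n$,
$$
|\dot\cP_R|_n\les A^2R^{-2},\qquad|\cP_R-\cP_{R_n}|_n\les A^2R^{-1},\qquad|\dot Q_R|_n\les\sigma_n|Q_R|_{n+1}\les\sigma_nAR.
$$
The second line of \eqref{eq:balance} with $R=\sigma_n^{-1/2}$ gives the first claim.

Initially $\cP_{R_0}=(m,0)+O(\ep)$, and it changes by at most $O(TA^2d^{-2})=O(A^2\sigma_0^{1/3})$. For a dyadic block $n'/2<k\leq n'$ with $n'\leq n$, \eqref{eq:rules} gives
$$
\sum_k[\cP_{R_n}]_k\les\sigma_{n'}^{-1}|\dot\cP_{R_{n'}}|_{n'}+A^2R_n^{-1}\les A^2\sigma_{n'}^{1/3}+A^2\sigma_n^{2/3}.
$$
Summing over the blocks, $|\cP-(m,0)|_n\les A^2\sigma_n^{1/3}$. The bound for $v$ now follows from the first claim.
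\end{proof}

Put $n_0=\lfloor\ep^{-1/2}\rfloor$, so that $\sigma_{n_0}\les\Lambda\ep^{5/2}$ and $R_{n_0}=c_0d$.

\begin{prop}[Newton's law]\label{prop:Newton}
We have $|\zeta-q|_{n_*}+|v/\ep-q'|\les\eta^{1/5}$.
\end{prop}

\begin{proof}
We may assume that $\tau\geq-2\tau_0$. Consider the sphere $|x-z_a|=c_0d$. Interpolating between Proposition~\ref{prop:outer} and \eqref{eq:boot} on a surrounding annulus, we get on this sphere
$$
|\pa_x(g-2\,\cU I)|_{n_0}+|\pa_tg|_{n_0}\les\eta^{1/4}d^{-2}.
$$
For the static metric $\ug+2\,\cU I$, the leading part of the quadratic form $\mathfrak t^{ij}$ is the Newtonian stress
$$
\frac1{4\pi}\Big(\pa_i\cU\,\pa_j\cU-\frac12\delta_{ij}|\nabla\cU|^2\Big).
$$
Inside the sphere $\cU$ is $m_a/|x-z_a|$ plus a harmonic function. The flux of the stress is $-m_a$ times the gradient of that function at $z_a$. So by \eqref{eq:balance} and \eqref{eq:force}, the vector $\Pi_a=(\cP^i_{c_0d})_{i=1}^3/(m_a\ep)$ satisfies
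$$
\Big|\frac{d\Pi_a}{d\tau}-\mathcal F_a(\tau,\zeta)\Big|_{n_0}\les\eta^{1/5}.
$$
By Lemma~\ref{lemma:momentum},
$$
\Big|\frac{d\zeta_a}{d\tau}-\Pi_a\Big|_{n_0}\les\ep^{-1}\big(A^2\sigma_{n_0}^{1/2}+A^4\sigma_{n_0}^{2/3}\big)\les\ep^{1/5}.
$$
The force $\mathcal F$ is analytic in $\zeta$ near $q$. Hence $\xi=(\zeta-q,\Pi-q')$ satisfies
$$
|d\xi/d\tau|_n\leq C|\xi|_n+O(\eta^{1/5}),\qquad n\leq n_0,
$$
and $\xi=O(\ep^{1/5})$ at $\tau=-2\tau_0$. Gronwall's inequality, for $n=0$, gives $|\xi|\les\eta^{1/5}$. Since $|\xi|_{n_0}\leq|\xi|+\rho|d\xi/d\tau|_{n_0}$ and $\rho$ is small, also $|\xi|_{n_0}\les\eta^{1/5}$.

For $k>n_0$ we have $[\zeta]_k=\rho(d\sigma_{k-1})^{-1}[v]_{k-1}$. Using Lemma~\ref{lemma:momentum} on dyadic blocks up to $n_1$, and \eqref{eq:boot} beyond, these terms sum to
$$
\les A^2d^{-1}\sigma_{n_0}^{-2/3}+d^{-1}\ep^{-\kappa}\les A^2\ep^{1/3}.
$$
The corresponding terms of $q$ are $O(2^{-n_0})$.
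\end{proof}

The bounds used so far are too weak to control the spin for a time $T$. For the mass and the spin we use instead that the exact Kerr metrics have no flux.

\begin{prop}\label{prop:param}
For $n\leq n_1$ we have $|\vartheta-\bar\vartheta|_n\les A^2\sigma_n^{1/3}$. Consequently,
\begin{equation}\label{eq:low}
|u|_n+|v|_n\les A^2\sigma_n^{1/3}+\sigma_nr^{3/4},\qquad|y|\leq R_n.
\end{equation}
\end{prop}

\begin{proof}
Let $\beta_n=\sup_t(|v|_n+|\vartheta-\bar\vartheta|_n)+\sigma_n$, so $\beta_n\les\eta$. Let $\hat g$ be the metric $g$ expressed as a tensor in the coordinates $(t,y)$, and define $\hat g_{v,\vartheta}$ similarly for frozen parameters. Both are vacuum metrics close to $\bg$, and the second is stationary.

For a Killing field $\xi$ of $\bg$ and any tensor $\gamma$, the current $D_{\bg}\Ein(\gamma)(\xi,\cdot)$ is the divergence of a two-form which is linear in $\gamma$ and $\nabla\gamma$ \cite{AD}. Let $J(\gamma)\in\RR^4$ consist of its integrals over the sphere $|y|=3m$, for $\xi=\pa_t$ and the three rotations. On linearized vacuum solutions $J$ does not depend on the sphere. It therefore vanishes on Lie derivatives, as one sees by cutting off the vector field. Moving the sphere to infinity shows that, suitably normalized, it equals $(\dot{\mathfrak m},\dot{\mathfrak a})$ on linearized Kerr metrics. So by Proposition~\ref{prop:inner}, $J=J(\hat g-\bg)$ satisfies
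$$
|J-(\mathfrak m-m,\mathfrak a)|_n\les\beta_n^2+\sigma_n.
$$

By Stokes' theorem $\dot J$ is the flux of the current. Since $\Ein(\hat g)=0$, this is the flux of the nonlinear terms of $\Ein$. It is an analytic functional of the $2$-jet of $\hat g$ on the sphere, and it vanishes to second order at $\bg$. It also vanishes at each $\hat g_{v,\vartheta}$, for which $J$ is constant. By Proposition~\ref{prop:inner} and \eqref{eq:rules}, the $2$-jets of $\hat g$ and $\hat g_{v,\vartheta}$ differ by $\les\eta^{1/2}\sigma_{n'}$ in $|\cdot|_{n'}$. Thus
$$
|\dot J|_{n'}\les\beta_n\eta^{1/2}\sigma_{n'},\qquad n'\leq n.
$$
We integrate this in time for $n'=0$, starting from $J=O(\ep)$, and use \eqref{eq:rules} on dyadic blocks. The result is $|J|_n\les\ep+\beta_n\eta^{1/2}\log$.

The parameters $G$ and $v$ are bounded by Proposition~\ref{prop:inner} and Lemma~\ref{lemma:momentum}. By \eqref{eq:center}, $\cC(u)$ is a constant of size $O(\ep)$. This bounds $\mathfrak c$ by the other parameters, up to $O(\ep+\sigma_n+\beta_n^2)$. Altogether
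$$
\beta_n\les A^2\sigma_n^{1/3}+\beta_n\eta^{1/2}\log+\beta_n^2,
$$
and the last two terms are absorbed. Finally, $u=h+(g_{v,\vartheta}-\bg)$ gives \eqref{eq:low}.
\end{proof}

\section{Non-zero energies}\label{sec:high}
For $k>n_1$ the damping acts on a time scale shorter than $L=\ep^{-2\kappa}$. On this scale the polynomial bound of Lemma~\ref{lemma:linear}(ii) is enough.

\begin{prop}\label{prop:high}
In a rigid zone, for $|y|\leq L$ and $t\geq-2\tau_0T$,
$$
\sum_{n_1<k\leq3T/2}\big([u]_k+[v]_k\big)\les\ep^{1/5}.
$$
\end{prop}

\begin{proof}
Expand the equation $E(g)=0$, written in the coordinates $(t,y)$, around $u=0$, $v=0$. For any curve $z$, $U=\bg(y+z(t))$ is a solution. So the terms linear in $(v,\dot v)$ equal $-\cL(z\cdot\pa\bg)$, and
$$
\cL(u-z\cdot\pa\bg)=\mathcal Q,
$$
where $\cL$ acts in the variables $(t,y)$, and $\mathcal Q$ is analytic and vanishes to second order in $(u,\pa u,\pa^2u,v,\dot v)$.

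In $|y|\leq C_1L$, \eqref{eq:low} gives $|u|_{n_0}+|v|_{n_0}\les\ep^{4/5}$. By interpolation with \eqref{eq:boot}, the derivatives of $u$ and $v$ up to order $p+2$ are $\les\ep^{1/2}$ in $|\cdot|_{n_0}$. They are also $\les\eta$ in $|\cdot|_{n_*}$. By \eqref{eq:rules},
$$
|f_1f_2|_{n_*}\leq|f_1|_{n_0}|f_2|_{n_*}+|f_1|_{n_*}|f_2|_{n_0}+2^{-\delta n_0}|f_1|_{n_*}|f_2|_{n_*}.
$$
Hence $|\pa^\beta\mathcal Q|_{n_*}\les\ep^{1/2}$ for $|\beta|\leq p$.

Apply Lemma~\ref{lemma:linear}(ii) on $[t-L,t]$ to $(TD)^k(u-z\cdot\pa\bg)$, multiply by $\varpi_{k,0}(t)$, and sum over $n_1<k\leq n_*$. The weights decrease in time, so the source contributes $\les L^{p+4}\ep^{1/2}\leq\ep^{1/4}$. The initial term is polynomially bounded in $\ep^{-1}$, and carries the factor $e^{-\gamma_k(L-1)}$ with $\gamma_kL\gtrsim\ep^{-\kappa}/\Lambda$. So it is negligible, and
$$
\sum_{k>n_1}\sup_{|y|\leq L}[u-z\cdot\pa\bg]_k\les\ep^{1/4}.
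$$
Applying $\cC$ and using \eqref{eq:center} gives $\sum_{k>n_1}[z]_k\les\ep^{1/4}$. This yields the bound for $u$, and \eqref{eq:rules} yields the one for $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For $t\leq-2\tau_0T$ the claims hold by inspection. For later times, Proposition~\ref{prop:outer} gives $|u|_n\les1/r$ in $r\geq\eta^{-2}$. In $r\leq\eta^{-2}$ we combine Proposition~\ref{prop:high} with \eqref{eq:low} for $n=n_1$, whose right side is $\les A^2\ep^{\kappa/3}\leq\eta^2$. This also bounds $v$. The last statement is Proposition~\ref{prop:Newton}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:close} the solution exists up to $t=\tau_*T$, and all the estimates above hold. With $R_1=R_*+2\tau_*$, it is vacuum in $t\geq0$, $|x|\leq10R_1T$. Statement (i) follows from Proposition~\ref{prop:Newton}.

The difference in (ii) is $\les\eta^{1/3}/r_0$. This follows from Proposition~\ref{prop:key} for $r\leq\eta^{-1}$, and from Proposition~\ref{prop:outer} elsewhere, since $\chi=0$ for $t\geq0$. Interpolating with \eqref{eq:boot}, for $M\geq2l+10$, gives (ii) with the factor $O(\eta^{1/7})$. Here $D$-derivatives need no interpolation, as they cost only $T^{-1}$.

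For (iii) we use the obstruction-free gluing theorem of Mao, Oh and Tao \cite[Theorem~1.7 and Remark~1.9]{MOT}. It concerns smooth vacuum data on $\{1<|x|<2\}$ and on $\{32<|x|<64\}$, and their averaged ADM charges. Suppose that the outer energy exceeds the inner one by a sufficiently small $\Delta>0$. Suppose also that the differences of the momenta, centers of mass and angular momenta, and the squared $H^2\times H^1$ distances of both data from the flat data, are at most a sufficiently small multiple of $\Delta$. Then the two data extend to smooth vacuum data on $\{1<|x|<64\}$.

Let $C_2$ be a large constant. For $t=0$ and $C_2d\leq|x|\leq5R_1T$ we have $|(T\pa_t)^k(g-\ug)|\les1/r$ for $k\leq3$, and
$$
\Delta_xg=\pa_t^2g+O(A^2r^{-2}d^{-2})=O(r^{-1}|x|^{-2}).
$$
The same holds for $T\pa_tg$. By elliptic regularity the data on each dyadic annulus, rescaled to unit size, are within $O(1/r)$ of the flat data in $H^2\times H^1$. By (ii), at $|x|\sim C_2d$ the energy is $\sum m_a+O(\eta^{1/7})$, the momentum is $O(\eta^{1/7})$, and the other charges are $O(d)$. Up to $|x|\sim R_1T$ the charges change by integrals of the quadratic terms of the constraints. These are $O(\ep^2)$ for energy and momentum, and $O(\ep^{-1})$ for the others.

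Now rescale by $R_1T$, and take as outer data those of Schwarzschild with unscaled mass $\sum m_a+\eta^{1/10}$. Then $\Delta\sim\eta^{1/10}/T$. The momentum is $O(\eta^{1/7}/T)$, the other charges are $O(d/T^2)$, and the squared norms are $O(\ep^5)$. All of these are $o(\Delta)$, so the gluing theorem applies. The glued data agree with those of $g$ in $|x|\leq2R_1T$, whose domain of dependence contains $\mathcal M$. This proves the theorem with $c=\kappa/100$.
\end{proof}

\end{document}
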